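\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\supp}{\operatorname{supp}}
\begin{document}
\title{Disentangling Atomic and Continuous Contributions to the Spectrum of the Giant Component}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that on the giant component of an Erd\H{o}s--R\'enyi graph of any fixed mean degree $c>1$, the degenerate eigenvalues converge to the atomic part of the limiting spectrum and the simple eigenvalues to its continuous part. For $1<c\le 7/2$, with high probability every degenerate eigenvalue has an eigenvector supported on $O(\ln N)$ vertices.
\end{abstract}

\section{Introduction}

The limiting spectrum of a supercritical Erd\H{o}s--R\'enyi graph has three constituents: the $\delta$-peaks of the finite clusters, the $\delta$-peaks of the giant component, and a continuum. K\"uhn \cite{Ku16} separated the first from the other two by adding percolation variables to the cavity equations (see \cite{AZ} for an earlier treatment of the Laplacian). He resolved the spectrum of the giant numerically at mean degree $c=2$, using a small regularizer. This leaves open which eigenvalues of a given large graph make up the peaks and which the continuum.

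Much is now known about the limit. Every tree eigenvalue gives a peak on the giant \cite{BG}, and the tree eigenvalues are exactly the totally real algebraic integers \cite{Sa15}. The mass at zero is explicit \cite{BLS}, and each other mass has a geometric representation \cite{Sa20}. A continuous part exists for all $c>1$ \cite{BSV}, and its absolutely continuous component has almost everywhere positive density \cite{BCS}. These results concern the limit or a fixed energy. They do not determine the multiplicities of the eigenvalues that form the continuum, whose positions are random. They would allow all of these to be double, for instance. Simplicity of the spectrum is known for denser graphs \cite{TV,LV,LL}, where the mean degree grows at least like a power of $\ln N$.

Here we show that multiplicity alone separates peaks from continuum, for every $c>1$ and without regularization (Theorem~\ref{t:lim}). Almost all simple eigenvalues have eigenvectors that are non-zero on almost all of the giant. We also control all multiplicities at once (Theorem~\ref{t:mult}). Outside a fixed finite set of energies, each eigenspace is spanned by states living on $O(\ln N)$ vertices and a bounded number of further vectors. For $1<c\le7/2$, which includes the case studied in \cite{Ku16}, one further vector suffices.

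The method is to remove some dangling trees from the giant and put them back one at a time. Each tree is likely to lift a degeneracy and unlikely to create one. Several ingredients are borrowed. A repeated eigenvalue is located through a smaller matrix, as in \cite{TV}. A corank is followed by an exponential potential, as in \cite{CTV}. The link between supports of eigenvectors and expansion appears in \cite{Sa20}, and poorly expanding sets are counted as in \cite{FR}. Lemma~\ref{l:block} uses the averaging argument of Powers \cite{Po}.

\section{Spectral Density and Multiplicities}

Fix $c>1$ and let $\Gamma$ be the giant component of $G=G(N,c/N)$. Edge weights are one; the weights $1/\sqrt c$ of \cite{Ku16} only rescale the energy. We write whp for ``with probability tending to one''. Constants depend only on $c$, and the constant $\delta>0$ may decrease from line to line.

For a graph $H$ with adjacency matrix $A_H$, put $V_\lambda=\ker(\lambda-A_H)$ and $m_\lambda=\dim V_\lambda$. The support of a space of vectors is the union of their supports. Let $F_R$ be the finite set of eigenvalues of graphs with fewer than $R$ vertices.

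The graph $G$ converges locally in probability to the Poisson Galton--Watson tree. Local convergence implies uniform convergence of spectral distribution functions (see \cite[Theorem 1]{Sa20} and the references there). Call the limiting measure $\rho$. By the law of large numbers for tree components, the contribution of the finite clusters converges in total variation to a purely atomic measure $\rho_{\rm fc}$. Hence, in probability and in Kolmogorov distance,
\begin{equation}
\frac1N\sum_\lambda m_\lambda(\Gamma)\,\delta_\lambda\ \longrightarrow\ \rho_{\rm gc}=\rho-\rho_{\rm fc}=\rho_{\rm gc}^{\rm at}+\rho^{\rm cont}_{\rm gc}\ .
\label{limit}
\end{equation}
The last sum is the decomposition into atomic and atomless parts. The total mass is the fraction $p_{\rm gc}$ of vertices in the giant. In particular $m_\lambda(\Gamma)/N\to\rho_{\rm gc}(\{\lambda\})$ for each fixed $\lambda$.

The giant consists of its 2-core $K$, whp of linear size, and a tree $T_v$ rooted at each $v\in K$. A \emph{branch} is a component of the complement of $K$, rooted at its vertex adjacent to $K$. Put
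\[
x=ce^{-c}=\mu e^{-\mu},\qquad 0<\mu<1 .
\]
We use the theorem of Ding, Lubetzky and Peres \cite[Theorem 1]{DLP}. It provides a model $\tilde\Gamma$, consisting of a random core $K$ and independent Poisson$(\mu)$ Galton--Watson trees $T_v$, such that for any sets $\mathcal A_N$ of graphs
\begin{equation}
\mathbb P(\tilde\Gamma\in\mathcal A_N)\to0\quad\Longrightarrow\quad\mathbb P(\Gamma\in\mathcal A_N)\to0\ .
\label{contig}
\end{equation}
We shall not need the law of $K$. Given $K$, the numbers of branches of each rooted shape $T$ at each core vertex of $\tilde\Gamma$ are independent Poisson variables with means
\begin{equation}
\mu\cdot\frac{\mu^{|T|-1}e^{-\mu|T|}}{|\Aut T|}=\frac{x^{|T|}}{|\Aut T|}\ ,
\label{intensity}
\end{equation}
where automorphisms fix the root.

Finally, define $\gamma$ and $\theta=\theta(c)>0$ by
\begin{equation}
\ln\gamma=\frac{e^{1/\gamma}}{\gamma}\ ,\qquad
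\frac1\theta=\frac{\ln(1/(x\gamma))}{\ln\gamma}=\frac{c-\ln c}{\ln\gamma}-1\ .
\label{theta}
\end{equation}
The left side of the first equation increases with $\gamma$ and the right side decreases. Comparing them gives $2.12<\gamma<2.13$.

\section{Supports of Eigenvectors}

Let $\partial S$ denote the set of vertices outside $S$ with a neighbour in $S$. Given an integer $L$, call a non-empty vertex set $S$ a \emph{cell} if
\begin{itemize}
\item every vertex of $\partial S$ has at least two neighbours in $S$;
\item every component of the graph induced by $S$ has at least $L$ vertices;
\item $S\cup\partial S$ induces a connected graph.
\end{itemize}
Let $\psi$ be an eigenvector with eigenvalue $\lambda\notin F_L$ and support $S$. The eigenvalue equation on $\partial S$ gives the first property. The second holds because $\psi$ restricts to an eigenvector of each component of $S$. Splitting $\psi$ over the components of $S\cup\partial S$ therefore writes it as a sum of eigenvectors whose supports are disjoint cells.

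\begin{lemma}\label{l:cells}
There are positive constants $L\ge2$, $C_0$, $C$, $a$ and $\beta<1$ with the following properties. Put $s_N=C_0\ln N$, and call a cell small if it has at most $s_N$ vertices. Then whp in $\Gamma$:
\begin{enumerate}
\item[(i)] every cell is small or contains at least $2\beta N$ core vertices;
\item[(ii)] for any fixed $R$, the small cells of size at least $R$ cover at most $Ce^{-aR}N$ vertices;
\item[(iii)] the graphs induced by small cells have altogether at most $N^{1-\delta}$ distinct eigenvalues;
\item[(iv)] $|K|\ge\beta N$, there are at most $cN$ edges, and $|T_v|\le s_N$ for all $v\in K$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $0<\eta<1$, call a pair $(S,D)$ of disjoint vertex sets of $G$ \emph{tight} if $|D|\le\eta|S|$, $\partial S\subset D$, and $S\cup D$ is connected. Let $X_s$ count the tight pairs with $|S|=s\le\alpha N$. The expected number of $t$-vertex trees in $G$ is $\binom Nt t^{t-2}(c/N)^{t-1}\le N(ec)^t$. Hence
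\[
\E X_s\le N\sum_{j\le\eta s}\binom{s+j}{j}(ec)^{s+j}e^{-cs(1-2\alpha)}
\le N\Big[ce^{1-c+2\alpha c}\,(2e^2c/\eta)^{\eta}\Big]^s .
\]
Since $ce^{1-c}<1$, we can choose $\eta,\alpha,a>0$ so that
\begin{equation}
\E X_s\le Ne^{-2as}\qquad(s\le\alpha N)\ .
\label{Xs}
\end{equation}

Decrease $\alpha$ so that whp every set of $t\le2\alpha N$ vertices spans at most $(1+\eta/4)t$ edges. This is possible because the failure probability is at most $\sum_{t\le2\alpha N}(eN/t)^t(ect/2N)^{(1+\eta/4)t}$. Take $L\ge4/\eta$. Let $S$ be a cell of size $s\le\alpha N$, and put $j=\min(|\partial S|,s)$. Counting the edges spanned by $S$ and $j$ of its boundary vertices gives
\[
(1-1/L)s+2j\le(1+\eta/4)(s+j)\ .
\]
Thus $j\le\eta s<s$, and $(S,\partial S)$ is tight. By (\ref{Xs}), whp no cell has size in $(s_N,\alpha N]$, provided $C_0\ge1/a$.

Subcritical Poisson Galton--Watson trees have sizes with exponential tails. So (\ref{contig}) gives $\max_v|T_v|\le s_N$ whp if $C_0$ is large, and the rest of (iv) is standard. It also gives $\sum_v|T_v|\mathbf 1_{\{|T_v|\ge L\}}\le\alpha N/2$ whp if $L$ is large. If a cell $S$ meets $T_v$ but omits $v$, then $T_v$ contains a whole component of $S$, so $|T_v|\ge L$. Consequently $|S|\le L|S\cap K|+\alpha N/2$. This proves (i) for $\beta\le\alpha/(4L)$.

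For (ii), fix $R'>R$. Whether a vertex lies in the set $S$ of a tight pair with $R\le|S|\le R'$ depends on a bounded neighbourhood. By local convergence the fraction of such vertices tends in probability to a constant, which by (\ref{Xs}) is at most $\sum_{s\ge R}se^{-2as}\le\frac12Ce^{-aR}$. Small cells of size above $R'$ cover an expected fraction at most $Ce^{-aR'}+o(1)$. Apply Markov's inequality and let $R'\to\infty$.

For (iii), put $t=\ln N/(2\ln(4ec))$. Small cells of size at least $t$ contribute at most $\sum_{t\le s\le s_N}sX_s$ eigenvalues, a sum with mean at most $CNe^{-at}$. The expected number of connected subgraphs with $s<t$ vertices and $s+1$ edges is at most $c^2t^5(ec)^t/N\to0$. So whp the components of the remaining cells are trees or unicyclic. There are at most $t^34^t$ such graphs, and they have at most $t^4\sqrt N$ eigenvalues.
\end{proof}

An eigenvector with at most $s_N$ non-zero entries will be called \emph{compact}. Let $W_\lambda\subset V_\lambda$ be the span of the compact eigenvectors, and put
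\[
r_\lambda=\dim V_\lambda-\dim W_\lambda\ .
\]
Fix $R_1\ge L$ with $Ce^{-aR_1}\le\beta$. Call a connected simple graph \emph{good} if
\begin{itemize}
\item it has at most $N$ vertices and $cN$ edges, and at least $\beta N$ core vertices;
\item it satisfies (i);
\item its small cells of size at least $R_1$ cover at most $\beta N$ vertices.
\end{itemize}
Then $\Gamma$ is good whp. From now on $N$ is so large that $s_N<\beta N$.

\begin{lemma}\label{l:good}
Deleting branches from a good graph leaves it good. In a good graph, for $\lambda\notin F_{R_1}$, we have $|\supp W_\lambda|\le\beta N$, while every vector in $V_\lambda\setminus W_\lambda$ is non-zero on at least $2\beta N$ core vertices.
\end{lemma}

\begin{proof}
Take a cell $S$ of the reduced graph and add the deleted branches attached to $S$. The result is a cell of the original graph with the same core vertices. If these number fewer than $2\beta N$, it is a small cell containing $S$. Both conditions on cells are therefore inherited, and the other conditions are clear.

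For $\lambda\notin F_{R_1}$, a compact eigenvector splits over small cells, each of size at least $R_1$. A vector outside $W_\lambda$ has a piece on a cell that is not small.
\end{proof}

In particular, whether an eigenvector belongs to $W_\lambda$ can be read off from its restriction to the core.

\section{Cavity Analysis of Dangling Trees}

For a finite tree $T$ with root $o$, let $g_T(\lambda)=\langle e_o,(\lambda-A_T)^{-1}e_o\rangle$. We regard this rational function as taking values in $\R\cup\{\infty\}$. It obeys the cavity recursion
\begin{equation}
g_T=\frac1{\lambda-\sum_jg_{T_j}}\ ,
\label{cavity}
\end{equation}
where the $T_j$ are the subtrees at the children of $o$.

\subsection{Attaching One Tree}

Let $u$ be a vertex of $H$, and write $V=V_\lambda(H)$. If $u\in\supp V$, put $y=0$. Otherwise the equation $(\lambda-A_H)\chi=e_u$ is solvable, and $y=1/\chi(u)\in\R\cup\{\infty\}$ does not depend on the solution chosen.

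\begin{lemma}\label{l:attach}
Form $H'$ by joining the root of $T$ to $u$. Let $\tilde V$ be the space of restrictions to $H$ of the vectors in $V_\lambda(H')$. Then
\[
\tilde V=\begin{cases}
\{\psi\in V:\psi(u)=0\}&\text{if } g_T(\lambda)\ne y,\\
V&\text{if } g_T(\lambda)=y\text{ and }u\in\supp V,\\
V\oplus\R\chi&\text{if } g_T(\lambda)=y\text{ and }u\notin\supp V.
\end{cases}
\]
\end{lemma}

\begin{proof}
Let $\psi$ and $\varphi$ be vectors on $H$ and $T$, and put $s=\psi(u)$, $t=\varphi(o)$. The eigenvalue equation on $H'$ reads
\[
(\lambda-A_H)\psi=te_u\ ,\qquad(\lambda-A_T)\varphi=se_o\ .
\]
By the spectral theorem, the pairs $(s,t)$ allowed by the second equation form the line through the origin of slope $g_T(\lambda)$. At a pole this means that $s=0$ and $t$ is arbitrary. Likewise the pairs allowed by the first equation form the line of slope $y$. If the lines differ, the solutions are those with $s=t=0$. If they agree, every solution of the first equation extends to $H'$.
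\end{proof}

Thus the space can grow only if $g_T(\lambda)$ takes one prescribed value. We next construct random trees for which this is unlikely at every $\lambda\ne0$.

\subsection{Trees with Well-Spread Cavity Fields}

For $j\in\{0,\dots,15\}$, \emph{adding block $j$} to a rooted tree means the following. Take a path of three new vertices, join its first vertex to the old root, and make its last vertex the new root. Then give $3j$ leaves to each of these two vertices.

Fix $\lambda\ne0$ and use the variable $w=\lambda g$. Put $f(w)=\lambda^2/(\lambda^2-w)$, so that $f(f(w))=1+1/(\lambda^2-1-w)$. By (\ref{cavity}), block $j$ acts on $\R\cup\{\infty\}$ as the bijection $f\circ f_j$, where
\[
f_j(w)=3j+f(f(3j+w))=3j+1+\frac1{\lambda^2-1-3j-w}\ .
\]
For a finitely supported measure $\nu$, let $P\nu$ be the average of its images under the sixteen blocks. The norms below are those of the sequence of point masses.

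\begin{lemma}\label{l:block}
For every $\lambda\ne0$ we have $\|P\nu\|_\infty\le\|\nu\|_\infty$ and $\|P\nu\|_2\le\frac12\|\nu\|_2$.
\end{lemma}

\begin{proof}
The first bound holds because the maps are bijections. For the second we may ignore the common bijection $f$. The intervals $J_j=\{w:|\lambda^2-1-3j-w|<1\}$ are pairwise disjoint, and so are the intervals $I_j=[3j,3j+2]$. The map $f_j$ sends the complement of $J_j$ into $I_j$. Hence the images under $f_j$ of $\nu\mathbf 1_{J_j^c}$ are orthogonal, and their sum has norm at most $4\|\nu\|_2$. By Cauchy--Schwarz, $\sum_j\|\nu\mathbf 1_{J_j}\|_2\le4\|\nu\|_2$ as well. Add the two bounds and divide by $16$.
\end{proof}

Blocks work uniformly in $\lambda$, but they use many vertices. We combine them with a more economical family. Start from a path of three vertices rooted at one end. Repeatedly create a new root whose children are the old root and the centres of any number of stars, each with $k\ge0$ leaves. Let $\mathcal L_\ell$ be the set of resulting rooted trees with $\ell\ge3$ vertices, and put $Z_\ell=\sum_{T\in\mathcal L_\ell}1/|\Aut T|$.

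\begin{lemma}\label{l:family}
Distinct trees of $\mathcal L_\ell$ have distinct rational functions $g_T$. Moreover $Z_\ell/\gamma^\ell$ tends to a positive constant.
\end{lemma}

\begin{proof}
Let $\ell>3$. By (\ref{cavity}), $g_T$ determines the sum $\sigma$ of the root spectral measures of the subtrees $T_j$. A star with $k$ leaves contributes $\frac12(\delta_{\sqrt k}+\delta_{-\sqrt k})$. The subtree at the old root has height at least two, so its root vector is not an eigenvector of $A^2$. It therefore gives mass less than one to each set $\{\pm\sqrt k\}$. The number of stars with $k$ leaves is thus $\lfloor\sigma(\{\pm\sqrt k\})\rfloor$. Subtracting the stars determines the function $g$ and the size of the subtree at the old root. The first claim follows by induction on $\ell$.

With weights $1/|\Aut|$, stars have generating function $ze^z$, and multisets of stars have $\exp(ze^z)$. Hence
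\[
\sum_\ell Z_\ell z^\ell=\frac{z^3}{1-z\exp(ze^z)}\ .
\]
The entire function $z\exp(ze^z)$ has positive coefficients in all degrees $\ge1$. So $1/\gamma$ is the unique pole of least modulus, and it is simple.
\end{proof}

Define a law $\pi_{\ell,n}$ as follows. Choose $T_0\in\mathcal L_\ell$ with probability $1/(Z_\ell|\Aut T_0|)$, and add $n$ independent uniformly chosen blocks. Write
\[
p(\lambda)=\max_{y\in\R\cup\{\infty\}}\pi_{\ell,n}\big(g_T(\lambda)=y\big)\ .
\]
A block adds at most $93$ vertices and multiplies $|\Aut|$ by at most $(45!)^2$. Given $n$, the final tree determines $T_0$ and the blocks. With $B=\ln((45!)^2x^{-93})$ we therefore have
\begin{equation}
\kappa_{\ell,n}\,\pi_{\ell,n}(T)\le\frac{x^{|T|}}{|\Aut T|}\ ,\qquad\kappa_{\ell,n}=x^\ell Z_\ell e^{-Bn}\ .
\label{thin}
\end{equation}

\begin{lemma}\label{l:spread}
For $\lambda\ne0$ we have $p(\lambda)\le2^{-n}$. Moreover $p(\lambda)\le2/Z_\ell+\xi(\lambda)$, where $\xi\ge0$ and $\sum_{\lambda\ne0}\xi(\lambda)^2\le4\ell\,4^{-n}$.
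\end{lemma}

\begin{proof}
Let $\nu$ be the law of $\lambda g_{T_0}(\lambda)$. Then $p(\lambda)=\|P^n\nu\|_\infty\le\|P^n\nu\|_2\le2^{-n}$.

Let $q(\lambda)$ be the probability that two independent copies of $T_0$ are distinct but have the same value of $g$ at $\lambda$. By Lemma~\ref{l:family}, two distinct trees agree at fewer than $2\ell$ points. Hence $\sum_\lambda q(\lambda)\le2\ell$.

Split $\nu=\nu'+\nu''$, where $\nu''$ consists of the atoms heavier than $2/Z_\ell$. No single tree has probability above $1/Z_\ell$. An atom of $\nu''$ of mass $m$ thus contributes at least $m^2-m/Z_\ell\ge m^2/2$ to $q(\lambda)$. So $\|\nu''\|_2^2\le2q(\lambda)$. Apply the first bound of Lemma~\ref{l:block} to $\nu'$ and the second to $\nu''$, and put $\xi=2^{-n}\sqrt{2q}$.
\end{proof}

\section{Averaging over Attachments}

We follow degeneracies and zeros of eigenvectors together. For a core vertex $v$, let $V^v_\lambda$ and $W^v_\lambda$ be the subspaces of $V_\lambda$ and $W_\lambda$ of vectors vanishing at $v$. Put $r^v_\lambda=\dim V^v_\lambda-\dim W^v_\lambda$.

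Let $h(d)=2^d-1$ for $d\ge0$, and $h(d)=0$ for $d<0$. For a deterministic set $\Lambda\subset\R\setminus F_{R_1}$ and a good graph $H$, define
\[
\Phi_1(H)=\frac1{|K|}\sum_{v\in K}\sum_{\lambda\in\Lambda}h(r^v_\lambda)\ ,\qquad
\Phi_k(H)=\sum_{\lambda\in\Lambda}h(r_\lambda-k+1)\quad(k\ge2)\ .
\]
Set these quantities to zero if $H$ is not good. Also let $\Phi_0$ be the constant $M=\min(2N,|\Lambda|)$, and put $b=\beta/4$.

\begin{lemma}\label{l:drift}
Form $H'$ by attaching a tree of law $\pi_{\ell,n}$ to an independent uniformly chosen core vertex $u$ of $H$. Suppose $p(\lambda)\le p\le\beta/8$ on $\Lambda$. Then for $k\ge1$
\begin{equation}
\E\,\Phi_k(H')\le(1-b)\,\Phi_k(H)+p\,\min\{\Phi_{k-1}(H),\,2N\}\ .
\label{drift}
\end{equation}
\end{lemma}

\begin{proof}
If $H$ is not good, neither is $H'$, by Lemma~\ref{l:good}. So assume that $H$ is good. Outcomes in which $H'$ is not good contribute zero, and hence satisfy every upper bound below.

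When $H'$ is good, membership in $W_\lambda$ is decided in both graphs by the same condition on the core. In particular the kernel of the restriction from $H'$ to $H$ lies in $W_\lambda(H')$. We may therefore compute $r_\lambda(H')$ and $r^v_\lambda(H')$ in the space $\tilde V$ of Lemma~\ref{l:attach}. Each of these quantities then has two properties.
\begin{itemize}
\item It increases by at most one. An increase requires $u\notin\supp V_\lambda$ and $g_T(\lambda)=y$. Given $u$, this has probability at most $p$.
\item If it is positive, it decreases by one on an event of probability at least $\beta(1-p)$. To see this, take $\psi\notin W_\lambda$ in $V_\lambda$, respectively in $V^v_\lambda$. By Lemma~\ref{l:good}, at least $\beta N$ core vertices lie in $\supp\psi\setminus\supp W_\lambda$. If $u$ is one of them and $g_T(\lambda)\ne y$, then vanishing at $u$ removes one dimension and leaves $W_\lambda$ intact.
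\end{itemize}
A term $h(d)$ with $d\ge1$ thus has expectation after the step at most
\[
h(d)-\beta(1-p)2^{d-1}+p2^d\le(1-b)h(d)\ .
\]
It remains to count the terms that can change from $0$ to $1$.

For $k=1$, fix $u$ and $v$. If $\lambda$ is not an eigenvalue of $H$, an increase of $r^v_\lambda$ requires $\chi(v)=(\lambda-A_H)^{-1}_{vu}=0$. This resolvent entry is not identically zero, because $H$ is connected and its expansion at infinity counts walks from $u$ to $v$. Its numerator is a cofactor, of degree less than $N$. Including the eigenvalues of $H$, there are at most $M$ candidates in $\Lambda$. None of them depends on $T$, so their contribution is at most $pM$.

For $k\ge2$, the candidates are the at most $N$ eigenvalues with $r_\lambda=k-1$. If $k\ge3$, each of them contributes one to $\Phi_{k-1}(H)$. If $k=2$, we use that an increase also requires $u\notin\supp V_\lambda$, in which case $r^u_\lambda=r_\lambda=1$. Averaged over $u$, the number of such $\lambda$ is at most $\Phi_1(H)$.
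\end{proof}

Creating a degeneracy thus takes two coincidences, one to produce a zero of an eigenvector and one to produce a second eigenvector. We now iterate (\ref{drift}).

\begin{lemma}\label{l:average}
There is a constant $R_0\ge R_1$ with the following property. Let $\ell,n$ depend on $N$, with $\ell\to\infty$ and $\kappa_{\ell,n}\ge(\ln N)^2/N$. For large $N$, all $k\ge1$, and every $\Lambda\subset\R\setminus F_{R_0}$ on which $p(\lambda)\le p\le\beta/8$,
\begin{equation}
\E\,\Phi_k(\tilde\Gamma)\le M(p/b)^k+2Ne^{-\beta^2(\ln N)^2/8}\ .
\label{main}
\end{equation}
\end{lemma}

\begin{proof}
Fix $n_0$ with $2^{-n_0}\le\beta/8$. Put $\kappa_0=\kappa_{3,n_0}$ and $\zeta=b\beta\kappa_0$.

Suppose $m_\lambda>\zeta N$ in a good graph. All algebraic conjugates of $\lambda$ have the same multiplicity, and $\operatorname{Tr}A^2\le2cN$. So $\lambda$ has degree below $1/\zeta$, and its conjugates are bounded by $\sqrt{2c/\zeta}$. Only finitely many algebraic integers qualify. Choose $R_0$ so that $F_{R_0}$ contains all of them that are eigenvalues of some graph. Then $\Phi_k\le N2^{\zeta N}$ for every graph and every $k\ge1$.

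Condition on $K$. We may assume $|K|\ge\beta N$, since otherwise $\tilde\Gamma$ is not good. For large $N$ the laws $\pi_{3,n_0}$ and $\pi_{\ell,n}$ have disjoint supports. By (\ref{intensity}), (\ref{thin}) and Poisson splitting, we can build $\tilde\Gamma$ from a random initial graph with core $K$ in two rounds, independent of that graph and of each other:
\begin{enumerate}
\item attach a Poisson$(\kappa_0|K|)$ number of trees of law $\pi_{3,n_0}$;
\item attach a Poisson$(\kappa_{\ell,n}|K|)$ number of trees of law $\pi_{\ell,n}$.
\end{enumerate}
The trees are independent, and they are attached at independent uniform core vertices.

In the first round, Lemma~\ref{l:spread} and (\ref{drift}) give $\E\Phi_k(H')\le(1-b)\Phi_k(H)+bN$. Iterate and average over the Poisson number of steps. At the end of the round
\[
\E\Phi_k\le N+N2^{\zeta N}e^{-b\kappa_0|K|}\le2N\ .
\]
Let $\phi_k(i)$ be the expectation of $\Phi_k$ after $i$ steps of the second round. Then $\phi_0(i)=M$ and $\phi_k(i+1)\le(1-b)\phi_k(i)+p\phi_{k-1}(i)$. Induction on $i$ gives
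\[
\phi_k(i)\le M(p/b)^k+2N(1-b+p)^i\ .
\]
Here $b-p\ge\beta/8$, and the number of steps is Poisson with mean at least $\beta(\ln N)^2$. Averaging over it proves (\ref{main}).
\end{proof}

\section{Results and Discussion}

\begin{theorem}\label{t:mult}
Let $c>1$, and let $\theta$ be given by (\ref{theta}). There are constants $C_0,R_0$ such that whp the following holds simultaneously for all $\lambda\notin F_{R_0}$. The eigenvectors of $\Gamma$ with eigenvalue $\lambda$ and at most $C_0\ln N$ non-zero entries span a subspace of $V_\lambda$ of codimension
\[
r_\lambda\le\max\{1,\lfloor1/\theta\rfloor\}\ .
\]
If $1<c\le7/2$, this bound equals one, and whp every degenerate eigenvalue of $\Gamma$, including those in $F_{R_0}$, has an eigenvector with at most $C_0\ln N$ non-zero entries.
\end{theorem}

\begin{proof}
Put $k=1+\max\{1,\lfloor1/\theta\rfloor\}$, so that $k\ge2$ and $k\theta>1$. Choose $\tau\in(0,1)$ with $(1-\tau)k\theta>1$, and set
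\begin{equation}
\ell=\Big\lfloor\frac{(1-\tau)\ln N}{\ln(1/(x\gamma))}\Big\rfloor\ ,\qquad n=\Big\lfloor\frac{\tau\ln N}{2B}\Big\rfloor\ .
\label{choice}
\end{equation}
By Lemma~\ref{l:family}, $Z_\ell$ is of order $N^{(1-\tau)\theta}$ and $\kappa_{\ell,n}$ is of order $N^{-1+\tau/2}$. Also $p(\lambda)\le2^{-n}\to0$ uniformly in $\lambda\ne0$. So Lemma~\ref{l:average} applies.

Let $\Lambda_*$ be the set of $\lambda\notin F_{R_0}$ with $\xi(\lambda)>1/Z_\ell$. By Lemma~\ref{l:spread} it has at most $4\ell Z_\ell^2$ elements, a number polynomial in $N$. On $\Lambda_*$ we have $p(\lambda)\le3\xi(\lambda)$, and on the rest of $\R\setminus F_{R_0}$ we have $p(\lambda)\le3/Z_\ell$.

Apply (\ref{main}) to each point of $\Lambda_*$ separately, with $M=1$, and once to the rest, with $M=2N$. Since $\Phi_k$ is additive in $\Lambda$ and $k\ge2$, we obtain for $\Lambda=\R\setminus F_{R_0}$
\[
\E\Phi_k(\tilde\Gamma)\le2N\Big(\frac3{bZ_\ell}\Big)^k+\frac9{b^2}\sum_{\lambda\ne0}\xi(\lambda)^2+o(1)\ \longrightarrow\ 0\ .
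\]
So the probability that $\tilde\Gamma$ is good and has $r_\lambda\ge k$ for some $\lambda\notin F_{R_0}$ tends to zero. By (\ref{contig}) the same holds for $\Gamma$, which is good whp.

For $1<c\le7/2$ we have $c-\ln c<2.25<3\ln2.12$, and hence $1/\theta<2$. A degenerate $\lambda\notin F_{R_0}$ then has $W_\lambda\ne0$. Each of the finitely many $\lambda\in F_{R_0}$ is a totally real algebraic integer, and so is an eigenvalue of a tree $T$ \cite{Sa15}. By (\ref{contig}) and (\ref{intensity}), whp some core vertex carries two copies of $T$. An eigenvector of $T$ on one copy, with its negative on the other, is a compact eigenvector of $\Gamma$.
\end{proof}

\begin{theorem}\label{t:lim}
For every $c>1$ there are $\delta,a,C>0$ such that the following hold.
\begin{enumerate}
\item[(a)] In probability,
\[
\frac1N\sum_{\lambda:\,m_\lambda(\Gamma)\ge2}m_\lambda(\Gamma)\,\delta_\lambda\to\rho_{\rm gc}^{\rm at}\ ,\qquad
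\frac1N\sum_{\lambda:\,m_\lambda(\Gamma)=1}\delta_\lambda\to\rho^{\rm cont}_{\rm gc}\ .
\]
The first limit is in total variation and the second in Kolmogorov distance.
\item[(b)] Whp $\Gamma$ has at most $N^{1-\delta}$ distinct degenerate eigenvalues. For all but $N^{1-\delta}$ of its simple eigenvalues, the eigenvector vanishes on at most $N^{1-\delta}$ vertices of $\Gamma$.
\item[(c)] For $R\ge R_0$, the atoms of $\rho_{\rm gc}$ outside $F_R$ have total mass at most $Ce^{-aR}$.
\end{enumerate}
\end{theorem}

\begin{proof}
We begin with (b). Use (\ref{main}) with the choice (\ref{choice}), $\Lambda=\R\setminus F_{R_0}$ and $p=2^{-n}$. Markov's inequality and (\ref{contig}) give $\Phi_1(\Gamma),\Phi_2(\Gamma)\le N^{1-\delta}$ whp. Call an eigenvalue exceptional if $\lambda\in F_{R_0}$, or $W_\lambda\ne0$, or $r_\lambda\ge2$. By Lemma~\ref{l:cells}(iii) and the bound on $\Phi_2$, there are at most $N^{1-\delta}$ exceptional eigenvalues. All other eigenvalues are simple, and their eigenvectors have altogether at most $N\Phi_1$ zeros on the core.

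Now fix $v\in K$. The subtrees descending from the non-core vertices of $T_v$ have at most $s_N^2$ eigenvalues in total. For any other $\lambda$, their functions $g$ are finite and non-zero, being ratios of products of their characteristic polynomials. The eigenvalue equation gives $\psi(\text{child})=g(\lambda)\,\psi(\text{parent})$, with $g$ that of the child's subtree. So $\psi$ has a zero on $T_v$ only if $\psi(v)=0$. The non-exceptional eigenvectors therefore have at most
\begin{equation}
s_NN\Phi_1+Ns_N^2\le N^{2-2\delta}
\label{zeros}
\end{equation}
zeros on $\Gamma$, after decreasing $\delta$. This proves (b).

Next fix $R\ge R_0$. The spaces $W_\lambda$ with $\lambda\notin F_R$ are mutually orthogonal, and they are supported on small cells of size at least $R$. By Lemma~\ref{l:cells}(ii) their dimensions sum to at most $Ce^{-aR}N$. Theorem~\ref{t:mult} bounds each $r_\lambda$ by a constant. Together with (b), this gives whp
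\begin{equation}
\sum_{\lambda\notin F_R,\ m_\lambda\ge2}m_\lambda\le Ce^{-aR}N+O(N^{1-\delta})\ .
\label{tail}
\end{equation}
For each fixed $\lambda$, (\ref{limit}) gives $m_\lambda\mathbf 1_{\{m_\lambda\ge2\}}/N\to\rho_{\rm gc}(\{\lambda\})$. Summing over any finite set outside $F_R$ and using (\ref{tail}) proves (c). Summing over $F_R$ shows that the total variation norm of the difference in the first limit of (a) is whp at most $2Ce^{-aR}+o(1)$. Let $R\to\infty$. The second limit follows by subtraction from (\ref{limit}).
\end{proof}

Theorem~\ref{t:lim} turns the decomposition of the spectrum into a counting rule for a single graph. The fraction of states on the giant that belong to degenerate levels converges to $\rho^{\rm at}_{\rm gc}(\R)/p_{\rm gc}$, and
\[
\frac1N\,\#\{\text{distinct eigenvalues of }\Gamma\}\ \longrightarrow\ \rho^{\rm cont}_{\rm gc}(\R)\ ,
\]
which is positive by \cite{BSV}. The finite clusters have only $o(N)$ distinct eigenvalues, because their spectrum converges in total variation to an atomic measure. The simple eigenvalues of the whole matrix therefore also yield $\rho^{\rm cont}_{\rm gc}$, with no need to identify clusters.

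The same number governs the dynamics started from one site. The dimension of the span of $e_v,Ae_v,A^2e_v,\dots$ is the number of $\lambda$ with $v\in\supp V_\lambda$. By (\ref{zeros}), whp it equals $(\rho^{\rm cont}_{\rm gc}(\R)+o(1))N$ for all but $o(N)$ vertices of the giant.

The order $\ln N$ in Theorem~\ref{t:mult} cannot be lowered. Let $q$ be a prime comparable to a small multiple of $\ln N$. By (\ref{contig}) and (\ref{intensity}), whp some core vertex carries three paths of $q-1$ vertices. Then $2\cos(2\pi/q)$ is a degenerate eigenvalue. Its algebraic degree is $(q-1)/2$, so each of its eigenvectors has at least that many non-zero entries.

The value $7/2$ comes from the growth rate of the family $\mathcal L_\ell$, and we do not expect it to mark a transition. Also, an eigenvector without zeros need not be extended. The estimate of about $10\%$ localized states at $c=2$ in \cite{Ku16} includes both the peaks and Anderson-localized bands in the tails. Our results characterize the weight of the peaks exactly, but they do not locate a mobility edge within the continuum. For rigorous work on that separate question we refer to \cite{AB,BO}.

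\end{document}
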